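\documentclass{amsproc}
\usepackage{amssymb}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\dk}{d_\kappa}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Minkowski--Hlawka Theorems for Symmetric Spaces of Noncompact Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the unit neighborhood of any compact convex set in an $n$-dimensional hyperbolic space (real, complex, quaternionic or octonionic) has an invariant packing of density at least $c^n$, with $c>0$ absolute. For arbitrary compact sets, in symmetric spaces of any rank, we prove a bound that loses only a power of the logarithm of the volume. The latter comes from a theorem on unimodular groups, in which the excluded volume of the covering bound is replaced by a convolution norm.
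\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations}

A classical argument shows that every convex body $K\subset\BR^n$ has a packing of density at least
\begin{equation}\label{eq: Euclid}
\frac{\vol K}{\vol (K-K)}\geqslant 4^{-n}.
\end{equation}
By the Minkowski--Hlawka theorem \cite{Hlawka}, this is achieved even by lattices. The inequality in \eqref{eq: Euclid} is due to Rogers and Shephard \cite{RS}. The bound is independent of the size and the shape of $K$.

Let $X$ be a symmetric space of noncompact type, $G$ the identity component of its isometry group, and $o\in X$. Following Bowen and Radin \cite{BR1,BR2,Bowen}, the {\it optimal density} $D(K)$ of a body $K\subset X$ is the supremum, over $G$-invariant random packings by copies of $K$, of the probability that $o$ is covered. For the ball $B_R$, the analogue of \eqref{eq: Euclid} is the covering bound
\begin{equation}\label{eq: covering}
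D(B_R)\geqslant \frac{\vol B_R}{\vol B_{2R}},
\end{equation}
whose right side decays exponentially in $R$. In real hyperbolic $n$-space, Gil Fern\'andez, Kim, Liu and Pikhurko \cite{GKLP} improved \eqref{eq: covering} by a factor of order $n(R+\log n)$ for large $n$, which leaves the decay exponential. On the other hand, the upper bound $2^{-(0.599+o(1))n}$ of Cohn and Zhao \cite{CZ} does not decay with $R$. See \cite{Wackenhuth} for the framework and for upper bounds in other symmetric spaces.

It is natural to ask whether hyperbolic space has a bound of the type \eqref{eq: Euclid}, and whether the exponential decay in \eqref{eq: covering} is ever genuine. In this paper, we shall answer the first question affirmatively for all convex bodies of thickness one, and the second negatively for all $X$.

\subsection{Main theorems}

Let $N_u(K)$ denote the closed $u$-neighborhood of $K$. In rank one, we normalize the curvature to lie in $[-4,-1]$.

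\begin{thm}\label{thm: convex}
There is an absolute constant $c>0$ with the following property. If $X$ has rank one and dimension $n$, and $K\subset X$ is nonempty, compact and convex, then
\[
D(N_1(K))\geqslant c^{\,n}.
\]
\end{thm}

By \cite{CZ}, the exponential dependence on $n$ is unavoidable. The same proof applies to quasiconvex subsets of hyperbolic groups (Corollary \ref{cor: groups}). If a logarithmic loss is allowed, we may drop both the convexity and the condition on the rank.

\begin{thm}\label{thm: general}
Let $X$ have rank $r$ and $s$ indivisible positive restricted roots. There is $c_X>0$ such that, for every nonempty compact $K\subset X$,
\[
D(N_1(K))\geqslant c_X\big(\log(2+\vol N_1(K))\big)^{-r-2s}.
\]
In particular, $D(B_R)\gg_X R^{-r-2s}$ for $R\geqslant 1$.
\end{thm}

This has no Euclidean counterpart: the unit neighborhood of a sphere of radius $R$ in $\BR^n$, $n\geqslant2$, packs only with density $O(1/R)$. We deduce Theorem \ref{thm: general} from a statement about arbitrary groups. For an integrable function $\psi$ on a unimodular group, let $\|\psi\|_{\rm op}$ be the norm of convolution by $\psi$ on $L^2$.

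\begin{thm}\label{thm: spectral}
Let $G$ be a unimodular, locally compact, second countable group, and $S=S^{-1}$ a compact neighborhood of the identity. There is a left-invariant point process on $G$ of intensity
\[
\frac{1}{800\,\|1_S\|_{\rm op}}
\]
such that, almost surely, $x^{-1}y\notin S$ for any two distinct points $x,y$ of the process.
\end{thm}

The covering argument gives the intensity $1/|S|$, while $\|1_S\|_{\rm op}$ can be of the order $|S|^{1/2}$. For example, a Cayley graph whose adjacency operator has norm $\lambda$ carries an invariant random independent set of density $1/(800(1+\lambda))$. For balls in $X$, Theorem \ref{thm: spectral} and \eqref{eq: Herz} below give
\[
D(B_R)\geqslant \frac{\vol B_R}{800\int_{B_{2R}}\Xi},
\]
where $\Xi$ is Harish-Chandra's spherical function.

\subsection{Remarks}

In a finite region, one can order the copies of $K$ so that each conflicts with few of its predecessors. This is the idea behind Wilf's spectral bound for the chromatic number \cite{Wilf}. Such an order cannot be invariant, and when $G$ is not amenable the invariance cannot be restored by averaging.

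We restore it by analytic continuation. We use the order to construct a Gibbs measure of constant density $t$, and show that its correlation functions are holomorphic on a large disc in $t$. Their Taylor coefficients at $t=0$ do not involve the order, and they become invariant as the region grows.

Several ingredients come from statistical mechanics. The expansion of correlation functions in the density goes back to Morita and Hiroike \cite{MH}. The convergence results for such expansions, for instance \cite{JKT,Jansen}, reach densities of the order of the inverse excluded volume, which is the range of \eqref{eq: covering}. Equation \eqref{eq: rho} below is an ordered relative of the Kirkwood--Salsburg equation \cite[Chapter 4]{Ruelle}. The control of effective interactions by a majorant is in the spirit of Brydges and Kennedy \cite{BK}.

The constants have not been optimized. We do not treat thin convex bodies or periodic packings, and we do not know whether the logarithm in Theorem \ref{thm: general} is necessary.

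\section{Notations and preliminaries}

\subsection{Kernels}

Let $G$ be as in Theorem \ref{thm: spectral}, with a fixed Haar measure.

\begin{defn}\label{defn: kernel}
Let $\varphi:G\to[0,\frac12]\cup\{1\}$ be Borel, invariant under inversion, and equal to $1$ near the identity. Assume that $\varphi\in L^2(G)$ and that $f(x,y)=\varphi(x^{-1}y)$ is the kernel of a bounded operator $T$ on $L^2(G)$. For $A>0$, we call $f$ an {\rm $A$-kernel} if there is a Borel function $\beta:G\to\BR$ such that
\begin{align}
\int_{\beta(x)\leqslant\beta(y)} f(x,y)\,dx&\leqslant A &&\text{for all } y,\label{eq: A1}\\
\int_{\beta(w)\geqslant\max\{\beta(x),\beta(y)\}} f(w,x)f(w,y)\,dw&\leqslant A f(x,y) &&\text{if } f(x,y)<1.\label{eq: A2}
\end{align}
\end{defn}

No invariance is required of $\beta$. Throughout \S\S\ref{sec: majorants}--\ref{sec: invariance}, we fix an $A$-kernel and put
\[
\alpha=\frac1{27A},\qquad \kappa=3\alpha,\qquad \tau=\frac{3\alpha}{5}=\frac1{45A}.
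\]
To avoid atoms, we pull $f$ and $\beta$ back to $\Omega=G\times[0,1]$, equipped with the product measure. Breaking ties by a Borel injection $\Omega\to\BR$, we choose a Borel strict total order $\prec$ on $\Omega$ such that $x\prec y$ implies $\beta(x)\leqslant\beta(y)$.

\subsection{Finite sets}

The letters $P,U,V,W,Y$ denote finite subsets of $\Omega$ in \S\S\ref{sec: majorants}--\ref{sec: invariance}. We write $Y\cup y$ for $Y\cup\{y\}$, $Y\prec y$ if all points of $Y$ precede $y$, and $Y_{\prec y}$ for the set of points of $Y$ that precede $y$. Put
\[
\chi(y,Y)=\prod_{x\in Y}(1-f(x,y)),\qquad \chi(Y)=\prod_{y\in Y}\chi(y,Y_{\prec y}).
\]
We call $Y$ {\it admissible} if $\chi(Y)>0$. The admissible subsets of a compact set have bounded cardinality. Define
\[
\int F(U)\,dU=\sum_{k\geqslant0}\frac1{k!}\int F(\{x_1,\dots,x_k\})\,dx_1\cdots dx_k,\qquad \dk U=\kappa^{|U|}dU.
\]
We shall often use the rule $\int\sum_{V\subset U}F(V,U\smallsetminus V)\,dU=\iint F(V,W)\,dV dW$. For $U$ disjoint from $Y$, put
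\[
D_UF(Y)=\sum_{V\subset U}(-1)^{|U\smallsetminus V|}F(Y\cup V),
\]
so that $F(Y\cup W)=\sum_{U\subset W}D_UF(Y)$. For a function $F(y,Y)$, the difference $D_U$ acts on the second variable.

\section{Majorants}\label{sec: majorants}

In this section, we prove the two estimates on which the construction rests.

Call a pair $(y,U)$ {\it proper} if $U\neq\emptyset$, $U\prec y$ and $U\cup y$ is admissible. Given a Borel function $m(y,U)\geqslant0$ supported on proper pairs, define
\[
\ell(y,P)=m(y,P)+\begin{cases}2f(x,y),&\text{if } P=\{x\},\ x\prec y,\\ 0,&\text{otherwise},\end{cases}
\]
and
\[
E(y,U)=\sum_{\pi}\prod_{P\in\pi}\ell(y,P),
\]
where $\pi$ runs over the partitions of $U$. Thus $E(y,\emptyset)=1$, and $E(y,U)=0$ unless $U\prec y$.

\begin{lem}\label{lem: majorant}
There is a function $m$ as above such that $m(y,\{x\})\leqslant f(x,y)$,
\begin{equation}\label{eq: E}
\int E(y,U)\,\dk U\leqslant e^{1/3},
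\end{equation}
and, for all proper pairs,
\begin{equation}\label{eq: m}
m(y,U)=\alpha\int E(w,U\cup y)\,dw.
\end{equation}
\end{lem}

\begin{proof}
For $x\neq y$, put
\[
m_1(y,x)=\int m(y,U\cup x)\,\dk U,\qquad m_2(w;x,y)=\int m(w,U\cup\{x,y\})\,\dk U.
\]
Suppose that $m$ satisfies
\begin{equation}\label{eq: induction}
m_1(y,x)\leqslant f(x,y),\qquad \int m_2(w;x,y)\,dw\leqslant 9Af(x,y).
\end{equation}
Let $m'$ be the right side of \eqref{eq: m} on proper pairs, and zero elsewhere. We claim that $m'$ also satisfies \eqref{eq: induction}.

The function $\ell_1(w,x)=\int\ell(w,U\cup x)\,\dk U$ is at most $3f(w,x)$, and it vanishes unless $x\prec w$. By \eqref{eq: A1},
\[
\gamma(w):=\int_{U\neq\emptyset}\ell(w,U)\,\dk U\leqslant\kappa\int\ell_1(w,x)\,dx\leqslant3\kappa A=\tfrac13.
\]
The exponential formula gives $\int E(w,U)\,\dk U=e^{\gamma(w)}$, whence \eqref{eq: E}.

If $f(x,y)=1$, then $m_1'$ and $m_2'$ vanish, so assume $f(x,y)<1$. Separating the partitions according to whether $x$ and $y$ lie in the same block, we obtain
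\begin{align*}
I(x,y)&:=\iint E(w,U\cup\{x,y\})\,\dk U\,dw\\
&=\int e^{\gamma(w)}\big(\ell_1(w,x)\ell_1(w,y)+m_2(w;x,y)\big)\,dw\\
&\leqslant e^{1/3}(9+9)Af(x,y)\leqslant 27Af(x,y),
\end{align*}
by \eqref{eq: A2} and \eqref{eq: induction}. Therefore $m_1'(y,x)\leqslant\alpha I(x,y)\leqslant f(x,y)$. Moreover, every nonempty finite set is uniquely of the form $U\cup w$ with $U\prec w$, so
\begin{align*}
\int m_2'(w;x,y)\,dw&\leqslant\alpha\iiint_{U\prec w}E(w',U\cup w\cup\{x,y\})\,\dk U\,dw\,dw'\\
&\leqslant\frac\alpha\kappa I(x,y)\leqslant9Af(x,y).
\end{align*}
This proves the claim.

The map $m\mapsto m'$ is monotone. Its iterates, starting from $0$, increase to a function satisfying \eqref{eq: m} and \eqref{eq: induction}, hence also \eqref{eq: E}. Finally, $m(y,\{x\})\leqslant m_1(y,x)$.
\end{proof}

We now fix this $m$, along with a compact set $\Lambda\subset\Omega$. Until the end of \S\ref{sec: Gibbs}, all points lie in $\Lambda$.

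Let $J(y,Y)$ be a complex Borel function, defined when $Y\prec y$ and $Y\cup y$ is admissible. We call $J$ {\it dominated} if $J(y,\emptyset)=0$ and
\[
|D_UJ(y,Y)|\leqslant m(y,U)
\]
whenever $U\neq\emptyset$ and the left side is defined. Adding the points of $Y$ one at a time, we then have
\begin{equation}\label{eq: J bound}
|J(y,Y)|\leqslant\sum_{x\in Y}f(x,y).
\end{equation}
For $Y\prec y$, put $b(y,Y)=\chi(y,Y)e^{J(y,Y)}$ if $Y\cup y$ is admissible, and $b(y,Y)=0$ otherwise.

\begin{lem}\label{lem: b}
If $J$ is dominated, $Y\cap U=\emptyset$, and $Y\cup U\prec y$ is admissible, then
\[
|D_Ub(y,Y)|\leqslant E(y,U).
\]
\end{lem}

\begin{proof}
If $Y\cup y$ is not admissible, the left side is zero. If $f(x,y)=1$ for some $x\in U$, then $D_Ub(y,Y)=-D_{U\smallsetminus x}b(y,Y)$, while $E(y,U)\geqslant E(y,U\smallsetminus x)$. So we may assume that $Y\cup U\cup y$ is admissible.

For $V\subset U$, let
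\[
H(V)=\log\chi(y,Y\cup V)+J(y,Y\cup V).
\]
Then $\operatorname{Re}H\leqslant0$ by \eqref{eq: J bound}. Since $|\log(1-u)|\leqslant 2u$ on $[0,\frac12]$, we have $|D_PH(V)|\leqslant\ell(y,P)$ for $P\neq\emptyset$ and $V\subset U\smallsetminus P$.

Let $\widetilde H$ be the function on $[0,1]^U$, affine in each variable, that equals $H$ at the vertices. It is an average of values of $H$, and its mixed derivative $\partial_P\widetilde H$ is an average of values of $D_PH$. The lemma now follows from
\[
D_Ub(y,Y)=\int_{[0,1]^U}\partial_Ue^{\widetilde H}=\int_{[0,1]^U}e^{\widetilde H}\sum_\pi\prod_{P\in\pi}\partial_P\widetilde H.\qedhere
\]
\end{proof}

\section{Gibbs measures of constant density}\label{sec: Gibbs}

In this section, we construct a random admissible subset of $\Lambda$ of constant density $t$. Its points are created in the order $\prec$, at a rate chosen so that the order disappears from the resulting law.

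\subsection{A fixed point}

We call $(J,\rho)$ a {\it bounded pair} if $J$ is dominated, and $\rho$ is a complex Borel function on finite subsets of $\Lambda$ that vanishes on inadmissible sets and satisfies $\rho(\emptyset)=1$ and $|\rho(Y)|\leqslant\kappa^{|Y|}$. For $Y\prec y$, put
\[
q(y,Y)=\int_{U\prec y}D_Ub(y,Y)\,\rho(Y\cup U)\,dU.
\]
By Lemma \ref{lem: b} and \eqref{eq: E},
\begin{equation}\label{eq: q}
|q(y,Y)|\leqslant e^{1/3}\kappa^{|Y|},\qquad |q(y,\emptyset)-1|\leqslant e^{1/3}-1<\tfrac25.
\end{equation}
For complex $t$ with $|t|<\tau$, let $a(y)=t/q(y,\emptyset)$. Then $|a(y)|\leqslant\alpha$.

\begin{lem}\label{lem: fixed point}
There is a family of bounded pairs, holomorphic in $|t|<\tau$ and real for real $t$, such that
\begin{align}
J(y,Y)&=\int_{w\succ y}a(w)\big(D_yb(w,Y)-D_yb(w,\emptyset)\big)\,dw,\label{eq: J}\\
\rho(Y\cup y)&=a(y)\,q(y,Y)\qquad(Y\prec y).\label{eq: rho}
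\end{align}
In particular, $\rho(\{y\})=t$ for all $y\in\Lambda$.
\end{lem}

\begin{proof}
Given a bounded pair, define $J'$ and $\rho'$ by the right sides, with $\rho'(\emptyset)=1$. For $U\neq\emptyset$, Lemma \ref{lem: b} and \eqref{eq: m} give
\[
|D_UJ'(y,Y)|\leqslant\alpha\int_{w\succ y}|D_{U\cup y}b(w,Y)|\,dw\leqslant m(y,U).
\]
The function $\rho'$ vanishes on inadmissible sets, and $|\rho'(Y\cup y)|\leqslant\alpha e^{1/3}\kappa^{|Y|}\leqslant\kappa^{|Y|+1}$ by \eqref{eq: q}. So $(J',\rho')$ is a bounded pair.

Iterate this map, starting from $J=0$ and the function $\rho$ supported on $\emptyset$. The iterates are holomorphic in $t$ and real for real $t$. They are uniformly bounded, by \eqref{eq: J bound} and the compactness of $\Lambda$.

Both right sides contain the factor $t$, through $a$. Hence two families that agree modulo $t^j$ have images that agree modulo $t^{j+1}$. By the Schwarz lemma, the difference between the $j$-th iterate and the next is uniformly $O((|t|/\tau)^j)$. The limit is the required family.
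\end{proof}

\subsection{The associated measure}

Let $0<t<\tau$ and $B(y,Y)=a(y)b(y,Y)\geqslant0$. Define
\begin{equation}\label{eq: p}
p(Y)=\prod_{y\in Y}B(y,Y_{\prec y})\cdot\exp\Big(-\int_\Lambda B(w,Y_{\prec w})\,dw\Big).
\end{equation}

\begin{lem}\label{lem: probability}
The measure $p(Y)\,dY$ is a probability measure on admissible subsets of $\Lambda$, and its correlation function $\rho^*(Y)=\int p(Y\cup W)\,dW$ equals $\rho(Y)$.
\end{lem}

\begin{proof}
Let $I$ be a final segment of $\Lambda$, and let $Y$ precede $I$. Define
\[
M(I,Y)=\int_{W\subset I}\prod_{x\in W}B(x,Y\cup W_{\prec x})\exp\Big(-\int_IB(w,Y\cup W_{\prec w})\,dw\Big)dW.
\]
Write $h=B(\cdot,Y)$. Isolating the first point of $W$, we have
\[
M(I,Y)=e^{-\int_Ih}+\int_Ih(x)\,e^{-\int_{I_{\prec x}}h}\,M(I_{\succ x},Y\cup x)\,dx.
\]
As the measure has no atoms, symmetry gives $\int_Ih(x)(\int_{I_{\prec x}}h)^k\,dx=(\int_Ih)^{k+1}/(k+1)$, and therefore
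\[
\int_Ih(x)\,e^{-\int_{I_{\prec x}}h}\,dx=1-e^{-\int_Ih}.
\]
Since $h=0$ for large $|Y|$, downward induction on $|Y|$ shows that $M(I,Y)=1$. In particular, $p$ has total mass $M(\Lambda,\emptyset)=1$.

For $Y\prec y$, let $p_y(Y)$ be defined as in \eqref{eq: p}, with the integral restricted to $w\prec y$. Integrating out the points after $y$ by means of $M=1$, we find
\begin{align*}
\rho^*(Y)&=\int_{W\prec y}p_y(Y\cup W)\,dW,\\
\rho^*(Y\cup y)&=\int_{W\prec y}B(y,Y\cup W)\,p_y(Y\cup W)\,dW.
\end{align*}
Insert $B(y,Y\cup W)=\sum_{U\subset W}D_UB(y,Y)$ in the second formula and apply the first. This gives
\[
\rho^*(Y\cup y)=a(y)\int_{U\prec y}D_Ub(y,Y)\,\rho^*(Y\cup U)\,dU.
\]
By \eqref{eq: rho}, $\rho$ satisfies the same linear equation, and $\rho(\emptyset)=\rho^*(\emptyset)=1$. Both functions vanish on inadmissible sets, so $\epsilon=\sup_Y\kappa^{-|Y|}|\rho(Y)-\rho^*(Y)|$ is finite. Lemma \ref{lem: b} and \eqref{eq: E} give $\epsilon\leqslant\alpha\kappa^{-1}e^{1/3}\epsilon\leqslant\epsilon/2$. Hence $\epsilon=0$.
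\end{proof}

\begin{lem}\label{lem: Gibbs}
Let $u(y)=\int_{w\succ y}a(w)D_yb(w,\emptyset)\,dw$ and $z(y)=a(y)e^{-u(y)}$. Then
\[
p(Y)=e^{-\int_\Lambda a}\,\chi(Y)\prod_{y\in Y}z(y).
\]
\end{lem}

\begin{proof}
Both sides vanish unless $Y$ is admissible. In that case, telescoping gives
\[
B(w,Y_{\prec w})=a(w)+\sum_{y\in Y_{\prec w}}D_yB(w,Y_{\prec y}).
\]
Integrating over $w$ and using \eqref{eq: J}, we get
\[
\int_\Lambda B(w,Y_{\prec w})\,dw=\int_\Lambda a+\sum_{y\in Y}\big(J(y,Y_{\prec y})+u(y)\big).
\]
The product in \eqref{eq: p} equals $\chi(Y)\prod_{y\in Y}a(y)e^{J(y,Y_{\prec y})}$, so the terms in $J$ cancel.
\end{proof}

\section{Invariance of the limit}\label{sec: invariance}

In this section, we let $\Lambda$ increase to $\Omega$. We write $\rho_\Lambda(Y;t)$ for the function in Lemma \ref{lem: fixed point}.

Consider simple graphs $H$ on the vertex set $Y\cup\{x_1,\dots,x_k\}$, with the weight $\omega(H)=\prod_{uv\in H}(-f(u,v))$. Call $H$ a {\it core} if each $x_i$ is joined to $Y$ by two paths that are disjoint except at $x_i$. Put
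\begin{equation}\label{eq: c}
c_k^\Lambda(Y)=\frac1{k!}\int_{\Lambda^k}\sum_{H\text{ core}}\omega(H)\,dx_1\cdots dx_k.
\end{equation}
The next lemma is the classical reduction of \cite{MH}; see also \cite{Jansen}.

\begin{lem}\label{lem: Taylor}
The Taylor series of $\rho_\Lambda(Y;t)$ at $t=0$ is $\sum_{k\geqslant0}c_k^\Lambda(Y)\,t^{|Y|+k}$.
\end{lem}

\begin{proof}
By Lemmas \ref{lem: probability} and \ref{lem: Gibbs}, for $0<t<\tau$,
\[
\rho_\Lambda(Y;t)=\frac{\int\chi(Y\cup W)\prod_{x\in Y\cup W}z(x)\,dW}{\int\chi(W)\prod_{x\in W}z(x)\,dW}.
\]
The function $z$ is bounded, holomorphic in $t$, and zero at $t=0$. So this is also an identity of power series in $t$.

Expand $\chi$ as a sum over graphs. The components not meeting $Y$ cancel the denominator. What remains is the sum over graphs in which every $x_i$ is connected to $Y$, with a factor $z$ at each vertex.

Join an auxiliary vertex $*$ to every point of $Y$, take the union of the blocks containing $*$, and delete $*$. By Menger's theorem, this writes the graph uniquely as a core with a connected rooted graph attached at each of its vertices. By the case $Y=\{v\}$ of the expansion, summing over the graphs attached at $v$ replaces $z(v)$ by $\rho_\Lambda(\{v\};t)=t$.
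\end{proof}

\begin{lem}\label{lem: ears}
The integral \eqref{eq: c} converges absolutely for $\Lambda=\Omega$.
\end{lem}

\begin{proof}
Fix a core $H$ and start with $V=Y$. If some vertex $x$ is not in $V$, follow its two paths until they first meet $V$. This gives a path with endpoints in $V$ and with $j\geqslant1$ interior vertices, all outside $V$. Add these vertices to $V$ and repeat.

Bound $f$ by $1$ on all unused edges, and integrate over the interiors of the paths in the reverse order. A path with endpoints $u,v$ contributes
\[
\langle f(u,\cdot),T^{j-1}f(v,\cdot)\rangle\leqslant\|\varphi\|_2^2\,\|T\|^{j-1},
\]
uniformly in $u$ and $v$.
\end{proof}

\begin{thm}\label{thm: criterion}
If $f$ is an $A$-kernel on $G$, then there is a left-invariant point process on $G$ of intensity $1/(50A)$ such that, almost surely, $f(x,y)<1$ for any two distinct points of the process.
\end{thm}

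\begin{proof}
Let $\Lambda$ run through an increasing compact exhaustion of $\Omega$. By Lemma \ref{lem: ears}, $c_k^\Lambda(Y)\to c_k^\Omega(Y)$, and $c_k^\Omega$ is $G$-invariant. Since $|\rho_\Lambda(Y;t)|\leqslant\kappa^{|Y|}$ on $|t|<\tau$, Lemma \ref{lem: Taylor} and Cauchy's inequality give $|c_k^\Lambda(Y)|\leqslant\kappa^{|Y|}\tau^{-|Y|-k}$. Thus, for $t=1/(50A)<\tau$, the correlation functions $\rho_\Lambda(Y;t)$ converge boundedly to the invariant function
\[
\rho(Y)=\sum_{k\geqslant0}c_k^\Omega(Y)\,t^{|Y|+k}.
\]
The number of points in any given compact set is bounded independently of $\Lambda$. Hence the measures $p(Y)\,dY$ have a weak limit point, which has correlation function $\rho$ and is determined by it. This process is therefore $G$-invariant. Its intensity is $t$, and it is admissible because $\rho(\{x,y\})=0$ when $f(x,y)=1$. Finally, project it from $\Omega$ to $G$.
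\end{proof}

\section{Packings in groups and in symmetric spaces}

\subsection{Proof of Theorem \ref{thm: spectral}}

Let $\lambda=\|1_S\|_{\rm op}$. The series $F(u)=2-2\sqrt{1-u}=\sum_{k\geqslant1}a_ku^k$ has positive coefficients, with $a_1=1$, $F(1)=2$ and $F^2=4(F-u)$. Put
\[
\psi=\lambda\sum_{k\geqslant1}a_k(1_S/\lambda)^{*k}.
\]
Then $\psi\geqslant1_S$, $\psi\in L^2(G)$, convolution by $\psi$ has norm at most $2\lambda$, and $\psi*\psi\leqslant4\lambda\psi$ everywhere.

Let $\varphi=1$ where $\psi>\frac12$, and $\varphi=\psi$ elsewhere. Since $\varphi\leqslant2\psi$, we have $\|T\|\leqslant4\lambda$, and $\varphi*\varphi\leqslant16\lambda\varphi$ wherever $\varphi<1$. So \eqref{eq: A2} holds with $A=16\lambda$ for any $\beta$.

Choose a positive continuous $\eta_0\in L^2(G)$ and let $\eta=\sum_{k\geqslant0}(T/8\lambda)^k\eta_0$. Then $\eta\in L^2(G)$, it is finite everywhere because $\varphi\in L^2(G)$, and $T\eta\leqslant8\lambda\eta$. Consequently,
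\[
\int_{\eta(x)\geqslant\eta(y)}f(x,y)\,dx\leqslant\frac{T\eta(y)}{\eta(y)}\leqslant8\lambda.
\]
This is \eqref{eq: A1} for $\beta=-\eta$. As $\varphi=1$ on $S$, Theorem \ref{thm: criterion} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm: general}}

Now let $G$ be the group attached to $X$ and $G_o$ the stabilizer of $o$. Normalize the Haar measure so that it projects to the volume of $X$. For a compact set $C\subset X$, unimodularity gives
\begin{equation}\label{eq: unimodular}
|\{g:x\in gC\}|=\vol C,\qquad x\in X.
\end{equation}
So an invariant process of intensity $t$, whose points $g$ give disjoint sets $gC$, defines a packing of density $t\vol C$. Taking a maximal $2$-separated subset of $K$, we also have
\begin{equation}\label{eq: growth}
\vol N_u(K)\leqslant\frac{\vol B_{u+2}}{\vol B_1}\vol N_1(K).
\end{equation}

We need two standard facts on $\Xi$. First, by \cite{Herz}, every integrable bi-$G_o$-invariant $\psi\geqslant0$ satisfies
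\begin{equation}\label{eq: Herz}
\|\psi\|_{\rm op}=\int_G\psi\,\Xi.
\end{equation}
Second, by \cite{Anker}, $\Xi(\exp H)\asymp e^{-\varrho(H)}\prod_\gamma(1+\gamma(H))$ on the closed positive chamber. Here $\gamma$ runs over the indivisible positive roots, and $\varrho$ is the half-sum of the positive roots with multiplicities. It follows that, for some $\epsilon>0$,
\begin{equation}\label{eq: Xi}
\int_{B_R}\Xi^2\ll(1+R)^{r+2s},\qquad \Xi(g)\ll e^{-\epsilon d(o,go)}.
\end{equation}

Let $C=N_1(K)$, $S=\{g:gC\cap C\neq\emptyset\}$ and $M=\{g:go\in N_2(K)\}$. For $g\in S$, the set $gN_2(K)\cap N_2(K)$ contains a unit ball. Hence $1_S\leqslant(\vol B_1)^{-1}1_M*1_{M^{-1}}$. The convolution in the opposite order has the same operator norm, and it is bi-$G_o$-invariant. By \eqref{eq: Herz},
\[
\|1_S\|_{\rm op}\ll\|1_{M^{-1}}*1_M\|_{\rm op}=\int_M\int_M\Xi(g^{-1}g')\,dg\,dg'.
\]
Split the integral according to whether $d(go,g'o)\leqslant R$. Applying \eqref{eq: Herz} to the restriction of $\Xi$ to $B_R$, and then \eqref{eq: Xi}, we obtain
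\[
\|1_S\|_{\rm op}\ll|M|(1+R)^{r+2s}+|M|^2e^{-\epsilon R}.
\]
Choose $R=\epsilon^{-1}\log(2+|M|)$. Since $|M|\ll\vol C$ by \eqref{eq: growth}, the assertion follows from Theorem \ref{thm: spectral}. \qed

\section{Packings in hyperbolic spaces}

In this section, we choose $\beta$ geometrically and make use of the restriction on $w$ in \eqref{eq: A2}. This removes the logarithm.

Let $Z$ be a geodesic metric space with $\delta$-thin triangles. A subset is {\it quasiconvex} if every geodesic between two of its points stays within $\delta$ of it. The implied constants below depend only on $\delta$, and $r_0\geqslant3$ is the constant of Lemma \ref{lem: A2}.

\begin{prop}\label{prop: hyperbolic}
Let a group $G$ as in Theorem {\rm\ref{thm: spectral}} act continuously on $Z$ by isometries, and let $K\subset Z$ be nonempty, compact and quasiconvex. Suppose that $h\geqslant1$, $v>0$, and
\begin{equation}\label{eq: hypothesis}
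|\{g:d(\xi,gK)\leqslant u\}|\leqslant e^{h(u+1)}v,\qquad \xi\in Z,\ u\geqslant0.
\end{equation}
Then there is an invariant point process on $G$ of intensity at least $e^{-O(h)}/v$ such that $d(xK,yK)\geqslant r_0$ for any two of its points.
\end{prop}

\begin{proof}
Let $F(u)=e^{-2hu}(1+u)^{-2}$. Put $f(x,y)=1$ if $d(xK,yK)<r_0$, and $f(x,y)=F(d(xK,yK))$ otherwise. In both cases,
\[
f(x,y)\leqslant e^{O(h)}F(\lceil d(xK,yK)\rceil).
\]
By \eqref{eq: hypothesis} and the compactness of $K$, the function $\varphi=f(1,\cdot)$ is integrable. So it belongs to $L^2(G)$ and $T$ is bounded. Fix $o\in Z$ and let $\beta(g)=d(o,gK)$.

Given $y$, let $\xi$ be a point of $yK$ nearest to $o$. If $\beta(x)\leqslant\beta(y)$, then $d(\xi,xK)\leqslant d(xK,yK)+O(1)$ by Lemma \ref{lem: A1}. The integral in \eqref{eq: A1} is therefore at most
\[
e^{O(h)}v\sum_{j\geqslant0}F(j)e^{hj}\leqslant e^{O(h)}v.
\]

Next, suppose that $R=d(xK,yK)\geqslant r_0$. For $w$ as in \eqref{eq: A2}, let $i=\lceil d(wK,xK)\rceil$ and $j=\lceil d(wK,yK)\rceil$. Applying Lemma \ref{lem: A1} twice, at a point of $wK$ nearest to $o$, we get $i+j\geqslant R-O(1)$. By Lemma \ref{lem: A2} and \eqref{eq: hypothesis}, the set of $w$ with given $i,j$ then has measure at most $e^{h(i+j-R)+O(h)}v$. Since
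\[
\sum_{i+j=k}(1+i)^{-2}(1+j)^{-2}\ll(1+k)^{-2},
\]
the integral in \eqref{eq: A2} is at most
\[
e^{O(h)}v\sum_{k\geqslant\max\{0,\,R-O(1)\}}\frac{e^{-2hk}e^{h(k-R)}}{(1+k)^2}\leqslant e^{O(h)}v\,F(R).
\]
Thus $f$ is an $A$-kernel with $A=e^{O(h)}v$, and Theorem \ref{thm: criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: convex}]
As $X$ is CAT$(-1)$, we may take $\delta$ to be an absolute constant. By the curvature bounds, the volume density in polar coordinates at radius $u$ lies between $u^{n-1}$ and $e^{2nu}$. Hence
\[
\frac{\vol B_{u+2}}{\vol B_1}\leqslant n(u+2)e^{2n(u+2)}\leqslant e^{6n(u+1)}.
\]
By \eqref{eq: unimodular} and \eqref{eq: growth}, the hypothesis \eqref{eq: hypothesis} holds with $h=6n$ and $v=\vol N_1(K)$. Since $r_0>2$, Proposition \ref{prop: hyperbolic} gives a packing by copies of $N_1(K)$ of density at least $e^{-O(n)}$.
\end{proof}

\begin{cor}\label{cor: groups}
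Let $\Gamma$ be a hyperbolic group with a finite generating set, and let $k\geqslant0$. There is $c>0$ such that every nonempty finite $k$-quasiconvex set $K\subset\Gamma$ admits an invariant random packing by left translates that covers the identity with probability at least $c$.
\end{cor}

\begin{proof}
Take $Z$ to be the Cayley graph, $\delta\geqslant k$ and $v=|K|$. Then \eqref{eq: hypothesis} holds with $h$ depending only on the number of generators.
\end{proof}

\appendix

\section{Quasiconvex sets}

In this appendix, we prove the two geometric lemmas used above. All the sets are nonempty, compact and quasiconvex in $Z$. Let
\[
(x|y)_p=\tfrac12\big(d(p,x)+d(p,y)-d(x,y)\big).
\]
Recall from \cite[Chapter III.H.1]{BH} that
\begin{equation}\label{eq: Gromov}
(x|z)_p\geqslant\min\{(x|y)_p,(y|z)_p\}-O(1),\qquad d(p,[x,y])=(x|y)_p+O(1).
\end{equation}
If $p$ is a point of $W$ nearest to $x$, then
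\begin{equation}\label{eq: projection}
(x|w)_p=O(1),\qquad w\in W.
\end{equation}
Indeed, the points of $[p,x]$ and $[p,w]$ at distance $(x|w)_p$ from $p$ are $O(1)$ apart. Thus $d(x,W)\leqslant d(x,p)-(x|w)_p+O(1)$.

\begin{lem}\label{lem: A1}
If $d(o,C)\leqslant d(o,W)$ and $p$ is a point of $W$ nearest to $o$, then $d(p,C)\leqslant d(W,C)+O(1)$.
\end{lem}

\begin{proof}
Choose $x\in C$ and $w\in W$ with $d(x,w)=d(C,W)$, and $y\in C$ with $d(o,y)\leqslant d(o,p)$. By \eqref{eq: Gromov} and \eqref{eq: projection}, one of $(o|y)_p$, $(y|x)_p$, $(x|w)_p$ is $O(1)$. In the first case $d(p,y)\leqslant2(o|y)_p=O(1)$. In the second, $p$ is within $O(1)$ of $[y,x]$, hence of $C$. In the third, $d(p,x)\leqslant d(x,w)+O(1)$.
\end{proof}

\begin{lem}\label{lem: A2}
There is $r_0=r_0(\delta)\geqslant3$ with the following property. Let $R=d(C_1,C_2)\geqslant r_0$ and $t_1,t_2\geqslant0$. Then there is $\xi\in Z$ such that every $W$ with $d(W,C_1)\leqslant t_1$ and $d(W,C_2)\leqslant t_2$ satisfies
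\[
d(\xi,W)\leqslant\max\{0,\,t_1+t_2-R\}+O(1).
\]
\end{lem}

\begin{proof}
Let $p_i\in C_i$ realize the distance $R$. Let $\xi\in[p_1,p_2]$ be at distance $u=\min\{t_1,R\}$ from $p_1$. Then $d(\xi,C_1)=u$ and $d(\xi,C_2)=R-u$. Choose $x_i\in C_i$ and $w_i\in W$ with $d(x_i,w_i)\leqslant t_i$.

By \eqref{eq: projection}, $(x_1|p_2)_{p_1}=O(1)$ and $(x_2|p_2)_{p_1}=R-(p_1|x_2)_{p_2}=R-O(1)$. For $r_0$ large enough, \eqref{eq: Gromov} forces $(x_1|x_2)_{p_1}=O(1)$. Therefore
\[
d(x_1,x_2)\geqslant d(x_1,p_1)+R+d(p_2,x_2)-O(1),
\]
and so $(x_1|x_2)_\xi=O(1)$.

By \eqref{eq: Gromov}, one of $(x_1|w_1)_\xi$, $(w_1|w_2)_\xi$, $(w_2|x_2)_\xi$ is $O(1)$. In these three cases, $d(\xi,W)$ is at most $t_1-u+O(1)$, $O(1)$ and $t_2-(R-u)+O(1)$ respectively. Each of these is within the stated bound.
\end{proof}

\end{document}
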